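# Kobayashi hyperbolicity of varieties with a big reductive representation of $\pi_1$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a smooth complex quasi-projective variety with a big Zariski dense representation of $\pi_1(X)$ into a semisimple group. We bound the derivative of every holomorphic disc in $X$ in terms of the distance from its centre to a fixed proper subvariety. In particular $X$ is pseudo Kobayashi hyperbolic. The same holds for big reductive representations when $X$ is of log general type, which proves Lang's conjecture on pseudo Kobayashi hyperbolicity for such varieties.

## 1. Introduction

A smooth algebraic curve with non-abelian fundamental group is covered by the disc $\mathbb D$. Holomorphic maps into it satisfy the little and big Picard theorems. They also satisfy Landau's theorem, which bounds $f'(0)$ in terms of $f(0)$. In higher dimension, the appropriate condition on $\pi_1$ goes back to Kollár.

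**Definition 1.1.** A linear representation $\rho$ of $\pi_1(X)$ is *big* if $\rho(\mathrm{Im}[\pi_1(Y^{\rm norm})\to\pi_1(X)])$ is infinite for every positive-dimensional closed subvariety $Y$ through a very general point. It is *reductive* if the Zariski closure of its image is reductive.

Suppose that $\rho$ is big and Zariski dense in a complex semisimple group. For projective $X$, Zuo [Zuo96] showed that the rational and elliptic curves are not Zariski dense, and Yamanoi [Yam10] showed that no entire curve is Zariski dense. The main theorem of Sun [Sun22] says that holomorphic maps from algebraic curves to $X$ are algebraic, unless they lie in a fixed proper subvariety. The strongest result we know of is the following.

**Theorem 1.2** (Cadorel–Deng–Yamanoi [CDY22, Theorem A]). *If $X$ is quasi-projective and $\rho$ is as above, then $X$ is of log general type and pseudo Picard hyperbolic. That is, holomorphic maps $\mathbb D^*\to X$ not contained in a fixed proper subvariety have no essential singularity.*

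Brody's lemma does not turn this into an estimate for discs, because the entire curve it produces may lie in the exceptional subvariety. Pseudo Kobayashi hyperbolicity is known when $X$ has a generically immersive period map [GS69]. Yamanoi proved it for subvarieties of log general type of semi-abelian varieties [Yam19, Yam23]. We prove it under the hypotheses of Theorem 1.2.

**Main Theorem.** *Let $X$ be a smooth quasi-projective variety, and let $\bar X$ be a smooth projective compactification with a Hermitian metric. Let $\rho:\pi_1(X)\to G(\mathbb C)$ be a big Zariski dense representation into a semisimple group. There are a proper Zariski closed set $Z\subsetneq\bar X$ containing $\bar X\setminus X$, and a constant $C$, with the following properties.*

*(a) Every holomorphic $f:\mathbb D\to X$ satisfies $\|f'(0)\|\le C\operatorname{dist}(f(0),Z)^{-C}$.*

*(b) $X$ is Kobayashi hyperbolic modulo $Z$: $d_X(x,y)>0$ whenever $x\notin Z$ and $y\ne x$.*

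*(c) Every holomorphic map $\mathbb D^*\to X$ with image not contained in $Z$ extends to $\mathbb D\to\bar X$.*

The new assertions are (a) and (b). Part (c) is Theorem 1.2, obtained by enlarging $Z$, and it contains Sun's statement. Part (a) is a lower bound for the Kobayashi–Royden metric, and (b) follows by integration.

**Remark 1.3.** A power of the distance in (a) cannot be avoided. If $X$ is a blow-up of a compact manifold $X_1$ as in the theorem, then off the exceptional set the Kobayashi–Royden metric of $X$ is pulled back from $X_1$.

Lang conjectured that a variety is of general type exactly when it is pseudo Kobayashi hyperbolic. For reductive representations we obtain the following.

**Theorem 1.4.** *Let $X$ be a smooth quasi-projective variety of log general type, and let $\rho:\pi_1(X)\to\mathrm{GL}_N(\mathbb K)$ be big. Then (a) and (b) hold for some $Z$ and $C$ in each of these cases:*

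1. *$\mathbb K=\mathbb C$ and $\rho$ is reductive;*
2. *$\operatorname{char}\mathbb K>0$ and $X$ is affine.*

**Corollary 1.5.** *For a smooth quasi-projective $X$ with a big reductive complex representation, the following are equivalent: $X$ is of log general type; its special set is a proper subset; it is pseudo Brody hyperbolic; it is pseudo Picard hyperbolic; it is pseudo Kobayashi hyperbolic.*

*Proof.* The first four are equivalent by [CDY22, Theorem C]. The first implies the last by Theorem 1.4, and the last implies the third. ∎

This strengthens Sun's result on reductive representations. See [Bru22, DY24] for related Brody and Picard statements. We do not treat non-reductive complex representations or non-affine $X$ in case (2), and we do not identify the smallest $Z$.

The proof rescales a sequence of discs violating (a) and passes to a limit, which is a differential field with a product formula. Several ideas are borrowed:

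- the rescaling is in the spirit of Zalcman and Brody;
- normalized limits of subharmonic functions come from Eremenko–Sodin [ES92];
- fields with a product formula appear as a framework for Nevanlinna theory in [Gub97];
- the auxiliary polynomials in Lemmas 4.4 and 5.1 adapt arguments of Yamanoi [Yam10, Yam15];
- the division into two types follows Zuo and Sun, in a form that rests on [Eys04, BBT24].

## 2. Sequences of discs, the dichotomy, and the strategy of the proof

From now on $\bar X\subset\mathbb P^N$ is smooth, $D=\bar X\setminus X$ is a simple normal crossing divisor, and $\omega=dd^c\log\|x\|$, where $dd^c\log|z|=\delta_0$. We write $\mathbb D(z,r)$ for discs, $\mathbb D_r=\mathbb D(0,r)$, and $dA$ for area measure.

The letter $Z$ denotes a hypersurface section $\{s=0\}\supset D$, of some degree $d$. Put $\lambda_Z=-\log\|s\|$, scaled so that $\lambda_Z\ge1$. Then $dd^c\lambda_Z=d\cdot\omega-[Z]$, and $\lambda_Z=O(\lambda_{Z'})$ when $Z\subset Z'$. By Łojasiewicz's inequality, (a) amounts to

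$$\log\|f'(0)\|\le C\lambda_Z(f(0)).\tag{L}$$

### 2.1. A criterion for Landau's inequality

**Definition 2.1.** A *$Z$-sequence* consists of holomorphic maps $f_n:\mathbb D_{R_n}\to X$ and numbers $\tau_n$, with $R_n,\tau_n\to\infty$, such that for every $R$

$$\int_{\mathbb D_R}f_n^*\omega+\int_{\mathbb D_R}\lambda_Z\circ f_n\,dA=O(\tau_n).$$

A semipositive $(1,1)$-form $\Theta$ on $X$ is *negligible* if, for some $Z$, every $Z$-sequence satisfies $\int_{\mathbb D_R}f_n^*\Theta=o(\tau_n)$ for all $R$. It is *tame* if, instead, $f_n^*\Theta$ is bounded on $\mathbb D_R$ by $C_R\tau_n\,dA$ plus a measure of mass $o(\tau_n)$. We say that $X$ has *property (N)* if $\omega$ is negligible.

**Proposition 2.2.** *Property (N) implies (L).*

*Proof.* For a disc $f$ not contained in $Z$, put $\mu=f^*\omega$, $w=\lambda_Z\circ f$ and $T(r)=\int_0^r\mu(\mathbb D_t)\,dt/t$. Let $M(z,r)$ be the mean of $w$ over $\mathbb D(z,r)$. Jensen's formula gives

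$$M(z,r)\le M(z,r/2)+d\,\mu(\mathbb D(z,r)),\qquad M(0,r)\le w(0)+d\,T(r).$$

We claim that for some $n\ge2$, every $f:\mathbb D_n\to X$ satisfies

$$2d\,\mu(\mathbb D_1)\le n+M(0,1).\tag{2.1}$$

Suppose that $f_n$ violates (2.1) for each $n$. Call $\mathbb D(z,r)\subset\mathbb D_{n/2}$ *heavy* if $2d\,\mu(\mathbb D(z,r))>n+M(z,r)$. The disc $\mathbb D_1$ is heavy, and for fixed $n$ the radii of heavy discs are bounded below. Choose a heavy disc for which $R_n=(n/2-|z|)/r$ is at least half its supremum, and rescale that disc to $\mathbb D_1$.

The new map is defined on $\mathbb D_{R_n}$, with $R_n\ge n/4$. No disc of radius $1/8$ centred in $\mathbb D_{R_n/2}$ is heavy. For such centres with $|z-z'|\le1/16$, we obtain

$$n+M(z,\tfrac18)\le2\big(n+M(z,\tfrac1{16})\big)\le8\big(n+M(z',\tfrac18)\big).$$

Put $\tau_n=n+M(0,1)$. Chaining these inequalities bounds $\int_{\mathbb D_R}w\,dA$, and then $\mu(\mathbb D_R)$, by $C_R\tau_n$. We have found a $Z$-sequence with $\mu(\mathbb D_1)\ge\tau_n/2d$, contrary to (N). This proves the claim.

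Now let $f:\mathbb D\to X$ have $f(0)\notin Z$, and put $\mu_j=\mu(\mathbb D_{n^{-j}})$. Applying (2.1) to $f((z/n)^j)$ gives

$$2dj\,\mu_j\le n+w(0)+d\,T(n^{-j}).$$

Maps $\mathbb D\to\mathbb P^N$ of area at most $1/2$ have uniformly bounded derivative on $\mathbb D_{1/2}$. This follows from Brody's lemma, since entire curves have area at least $1$. Let $j\ge0$ be least with $\mu_{j+1}\le1/2$. Then $\|f'(0)\|\le Cn^{j+1}$. If $j\ge1$, then $\mu_j>1/2$ and $T(n^{-j})\le C+\mu_j\log 2n$. The last display therefore gives $j\le Cw(0)$. ∎

Call a closed continuous semipositive $(1,1)$-form $\Theta$ on $X$ *admissible* if $\Theta=\theta+dd^c\psi_0$, with $\theta$ smooth on $\bar X$ and $\psi_0=O(\lambda_Z)$ for some $Z$. Integration against a cut-off function shows that $f_n^*\Theta$ has mass $O(\tau_n)$ on compact sets. Hence *an admissible form whose pull-backs to discs have subharmonic density is tame*.

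Call $\Theta$ *big* if $\{\theta\}+D'$ is a big class for some $\mathbb R$-divisor $D'$ supported on $D$. Let $\psi\le0$ be the potential of a Kähler current with analytic singularities in this class. After enlarging $Z$, every disc $f$ not contained in $Z$ satisfies

$$f^*\omega\le Cf^*\Theta+dd^c(\psi_1\circ f),\qquad \psi_1=C(\psi-\log\|s_{D'}\|-\psi_0)=O(\lambda_Z).\tag{2.2}$$

We also recall that a class containing a closed positive current which is smooth and strictly positive on some open set is big [Bou02].

### 2.2. The dichotomy

A *multivalued form* on $X$ is a polynomial

$$t^l+P_1t^{l-1}+\dots+P_l,\qquad P_i\in H^0(\bar X,\mathrm{Sym}^i\Omega^1(\log D)),$$

which splits as $\prod(t-\alpha_j)$ over a finite extension of $\mathbb C(X)$. Its *spectral covering* $\Sigma\to X$ is a desingularization of the normalization of $X$ in the splitting field. The roots $\alpha_j$ are logarithmic one-forms on $\Sigma$. Divide the quasi-Albanese variety of $\Sigma$ by the largest semi-abelian subvariety on which all $\alpha_j$ vanish. We denote the resulting morphism by $a:\Sigma\to A$.

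We use three results of non-abelian Hodge theory.

**(H1)** A reductive representation of $\pi_1(X)$ over a non-archimedean local field defines a multivalued form, through a pluriharmonic map to a building. The representation is bounded on the fundamental group of any smooth variety along which the roots vanish. If the local monodromy is unipotent, the roots have no poles on a smooth compactification of $\Sigma$. See [BDDM22], [CDY22] and [BBT24, §§10–11].

**(H2)** Fix $N$ and a non-archimedean valuation $v$ of $\bar{\mathbb Q}$. Consider the roots attached at $v$ to all semisimple rank $N$ local systems over $\bar{\mathbb Q}$ with unipotent local monodromy. The foliation defined by their common kernel is algebraically integrable. This is [BBT24, Theorem 11.1] for this absolute constructible set of local systems. The projective case is due to Eyssidieux [Eys04].

**(H3)** A semisimple local system with unipotent local monodromy deforms, among such local systems, to a polarized complex variation of Hodge structure [Moc06, Theorem 10.5]. The deformation scales the Higgs field, and this preserves unipotence; see also [BBT24].

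We also use a standard observation.

**(∗)** If $Y$ is a component of a general fibre of a morphism from a smooth variety $U$, the image of $\pi_1(Y)$ is a normal subgroup of $\pi_1(U)$, independent of $Y$. So a Zariski dense representation of $\pi_1(U)$ into a simple adjoint group is either trivial or Zariski dense on $\pi_1(Y)$.

We distinguish two types of smooth quasi-projective varieties $S$.

- **Type A.** $S$ carries a polarized complex variation of Hodge structure with unipotent local monodromy and generically immersive period map.
- **Type B.** $S$ has a big Zariski dense representation into a simple adjoint group. It also carries a multivalued form whose roots have no poles and span the cotangent space at a general point.

**Proposition 2.3.** *Let $G$ be simple and adjoint. Let $\beta:\pi_1(S)\to G(\bar{\mathbb Q})$ be big and Zariski dense, with quasi-unipotent local monodromy. Then a finite étale cover of $S$ is of Type A or Type B.*

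*Proof.* After passing to a neat subgroup of finite index, the local monodromy is unipotent. Let $V=\mathrm{Ad}\,\beta$, of rank $N$. If the foliation in (H2) has rank zero for some $v$, then finitely many multivalued forms already span the generic cotangent space. Their product makes $S$ of Type B.

Otherwise, for every $v$, a general leaf is a positive-dimensional fibre $Y$ of a morphism defined on a Zariski open subset. Let $\Gamma\lhd\pi_1(S)$ be the image of $\pi_1(Y)$. By bigness and (∗), $V|_\Gamma$ is absolutely irreducible. By (H1) it is $v$-bounded. Burnside's theorem shows that $\Gamma$ spans a $v$-adic lattice in $\operatorname{End}V$, and $\pi_1(S)$ preserves this lattice by normality. This holds for every $v$. Hence the sum $\mathbb V$ of the Galois conjugates of $\operatorname{End}V$ has discrete monodromy.

Fix one $v$. Let $\mathcal H$ be the variety of rank $N$ representations with unipotent local monodromy. For $\gamma\in\Gamma$, the regular function $\operatorname{tr}\gamma$ is $v$-bounded on $\mathcal H(\bar{\mathbb Q})$ by (H1), so it is locally constant. Let $V'$ be a Galois conjugate of $V$, and deform it to a variation $V''$ by (H3). Then $V''|_\Gamma\cong V'|_\Gamma$. By Schur's lemma $V''$ is a twist of $V'$ by a character, so $\operatorname{End}V'=\operatorname{End}V''$. Thus $\mathbb V$ underlies a polarized variation.

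Since its monodromy is discrete, its period map becomes proper after the boundary points with trivial local monodromy are added [Gri70, §9]. The fibres are then projective and have finite monodromy. As $\mathbb V$ is big, the general fibre is finite, and $S$ is of Type A. ∎

We prove (N) for Type A in Section 3. Section 4 studies what happens when (N) fails. Section 5 applies this to Type B, and Section 6 combines the two types with the quasi-Albanese map.

## 3. Type A varieties and variations of Hodge structures

**Proposition 3.1.** *A variety of Type A has property (N).*

*Proof.* Let $\Theta$ be the curvature of the Griffiths line bundle. It is semipositive, and strictly positive where the period map is immersive [Gri70]. Its pull-back to any disc is at most a fixed multiple of the Poincaré form [GS69], so $\Theta$ is negligible.

The Hodge metric has logarithmic growth on the canonical extension [CKS86]. Therefore $\Theta=\theta+dd^c\psi_0$ with $|\psi_0|\le C\log(1+\lambda_Z)$. It follows that $\Theta$ extends to a positive current in the class $\{\theta\}$, which is then big. So (2.2) holds with $D'=0$ and $\psi_1\le C\log(1+\lambda_Z)$.

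Given a $Z$-sequence, pass to a subsequence along which $f_n^*\omega/\tau_n\to\mu$ and $\psi_1\circ f_n/\tau_n\to u$ as distributions on $\mathbb C$. Then $u\le0$ and $dd^cu\ge\mu\ge0$. A subharmonic function on $\mathbb C$ that is bounded above is constant, so $\mu=0$. ∎

## 4. Differential fields with a product formula

Let $k\subset\mathbb C$ be a countable algebraically closed field over which the given data are defined. We write $x^\pm=\max(\pm x,0)$.

### 4.1. Generalities

**Definition 4.1.** A *Nevanlinna field* is a countable differential field $(F,{}')$ whose constants contain $k$, with a finite measure $\nu$ on a set of valuations $v:F^\times\to\mathbb R$, called *places*, such that:

- **(A1)** $v\mapsto v(\varphi)$ is integrable and $\int v(\varphi)\,d\nu=0$, for every $\varphi\in F^\times$;
- **(A2)** every valuation ring $\mathcal O_v$ is stable under the derivation;
- **(A3)** if $\varphi\in F^\times$ and $\varphi'=0$, then $v(\varphi)=0$ almost everywhere.

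Let $K$ be the set of $\varphi\in F$ with $v(\varphi)\ge0$ almost everywhere. By (A1), its nonzero elements have $v(\varphi)=0$ almost everywhere. So $K$ is a differential subfield, algebraically closed in $F$, and it contains the constants. It plays the role of the field of small functions. Discarding a null set, we assume that all places are trivial on $K$.

If $P\neq0$ is a polynomial expression of degree at most $N$ in $\varphi_1,\dots,\varphi_l$ over $K$, then (A1) gives

$$\int v(P)^+d\nu=\int v(P)^-d\nu\le N\int\max_i v(\varphi_i)^-\,d\nu.\tag{4.1}$$

**Lemma 4.2.** *Every place $v$ is of one of two kinds.*

- *Infinite: $v(\varphi')\ge v(\varphi)$ for all $\varphi$.*
- *Finite: there is an embedding $F\subset\kappa((s))$, with $\kappa$ the residue field, under which the derivation is $d/ds$ and $v=\delta_v\operatorname{ord}_s$ for some $\delta_v>0$.*

*Proof.* Let $\mathfrak m\subset\mathcal O_v$ be the maximal ideal. Suppose that some $t\in\mathfrak m$ has $t'\notin\mathfrak m$. The Taylor map $\varphi\mapsto\sum\overline{\varphi^{(j)}}s^j/j!$ is a local homomorphism $\mathcal O_v\to\kappa[[s]]$. Its kernel is a prime ideal other than $\mathfrak m$, hence zero. So $v$ is finite.

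Otherwise $\mathfrak m'\subset\mathfrak m$. If $v$ is trivial or discrete, units and uniformizers have integral logarithmic derivative, so $v$ is infinite. If the value group is dense, then for each $\epsilon>0$ the group $F^\times$ is generated by elements with $0\le v(\varphi)<\epsilon$. These satisfy $v(\varphi'/\varphi)>-\epsilon$, and again $v$ is infinite. ∎

If $F'/F$ is Galois, spread each place over its extensions using the Haar measure of the Galois group. Then (A1) and (A3) persist, as one sees from minimal polynomials.

**Lemma 4.3.** *If almost every finite place is unramified in $F'$, then $F'$ is a Nevanlinna field. Its field of small functions is the algebraic closure of $K$ in $F'$.*

*Proof.* Derivations lift along étale maps, so the strict henselization of $\mathcal O_v$ is stable under the derivation. This proves (A2) at unramified places.

Let $v$ be infinite. It remains so on the strict henselization, whose elements are units times elements of $F$. The residue characteristic is zero, so a finite extension of that field has a basis of radicals $y_i$ whose values are distinct modulo $v(F^\times)$. Now $v(y_i'/y_i)\ge0$ and $v(\sum c_iy_i)=\min v(c_iy_i)$. Hence every extension of $v$ is infinite.

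The last assertion follows from the Galois invariance of the measure. ∎

In particular we may adjoin $\bar K$ and assume that $K$ is algebraically closed.

**Lemma 4.4.** *Let $U$ be an affine $K$-variety with $K[U]\subset F$ stable under the derivation. Let $V\subset U$ be closed of codimension at least two. The finite places centred on $V$ form a null set.*

*Proof.* Let $d=\dim U$ and fix generators of $K[U]$. The polynomials of degree at most $N$ span a space of dimension at least $c_1N^d$, and differentiation raises degrees by at most a constant $c_2$.

Fix an integer $M$, and require $P,P',\dots,P^{(MN-1)}$ to vanish on $V$. By Leibniz's rule, each condition is $K$-linear once the preceding ones hold. The total codimension is $O\big(MN(N+c_2MN)^{d-2}\big)=O_M(N^{d-1})$. So a solution $P\ne0$ exists for large $N$.

At each place in question, $v(P)\ge MN\delta_v$. By (4.1), the integral of $\delta_v$ over these places is $O(1/M)$. Hence it is zero. ∎

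### 4.2. Varieties finite over a semi-abelian variety

**Theorem 4.5.** *Let $X^*$ be a normal $k$-variety with a finite morphism $(p,a):X^*\to\mathbb P\times A$, where $\mathbb P$ is a projective space and $A$ is semi-abelian. Let $F\supset k(X^*)$ be a Nevanlinna field such that $K$ contains the function field of $p(X^*)$ but not $k(X^*)$.*

*Suppose that almost every finite place has a centre in $X_0\cup V$, where $X_0\subset X^*$ is a smooth dense open set and $V$ is closed of codimension at least two.*

*Then there is a semi-abelian subvariety $B\ne0$ of $A$ with the following property. Every component $Y$ of a very general complex fibre of $X^*\to\mathbb P\times A/B$ maps onto a translate of $B$ and has $\bar\kappa(Y\cap X_0)=0$. The group $B$ depends only on the point $y\in A(F)$ defined by $a$.*

*Proof.* Assume that $K$ is algebraically closed.

*Step 1: the closure of $y$.* Let $\alpha$ be an invariant one-form on $A$. Then $\alpha(y')$ is integral at infinite places, because $\alpha$ is logarithmic. It is integral at almost every finite place, because $y$ is centred in $A$ there. So the logarithmic derivative $\xi$ of $y$ lies in $\operatorname{Lie}A\otimes K$.

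Let $\partial=\partial_K+\xi$, where $\partial_K$ differentiates coefficients. This is a derivation of the structure sheaf of $A_K$, and of any equivariant compactification defined over $k$. It satisfies $\varphi(y)'=(\partial\varphi)(y)$. Call a closed set *invariant* if its ideal is stable under $\partial$. Components of invariant sets are invariant.

Let $W\subset A_K$ be an invariant subvariety such that all constants of $K(W)$ lie in $K$. The Lie derivative along $\partial$ kills the translation-invariant forms defined over $k$. So quotients of such forms of top degree on $W$ are constants, and lie in $K$. Thus the Gauss map of $W$ is constant, and $W$ is a translate of a semi-abelian subvariety.

By (A3), this applies to the $K$-Zariski closure of $y$. Let $B$ be the resulting subgroup, which is defined over $k$. Translating by a $K$-point, we assume that $y$ is a generic point of $B_K$.

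*Step 2: invariant subvarieties.* Let $W\subset B_K$ be a nonempty invariant subvariety of least dimension. If $K(W)$ had a constant $c\notin K$, the closure of $\{c=t\}$ for general $t\in k$ would be a smaller invariant set. So $W$ is a translate of a subgroup $B'$.

Its image $b\in(B/B')(K)$ is invariant. This means that $b$ has the same logarithmic derivative as the image $\bar y$ of $y$. The coordinates of $\bar y-b$ are then constants, so $\bar y$ is a $K$-point. Hence $B'=B$ and $W=B$.

The same argument applies to every quotient of $B$. It follows that the invariant subvarieties of a toric bundle compactification $\bar B$ are orbit closures.

*Step 3: plurigenera.* Let $Y\subset X^*_K$ be the closure of the tautological $F$-point. It lies in the fibre over a $K$-point of $\mathbb P\times A/B$ that is $k$-generic in the image of $X^*$. This fibre is normal and finite over $B$, and $Y$ dominates $B$. So $Y$ is a component of the geometric generic fibre. In particular $Y$ is normal, $Y_0=Y\cap X_0$ is smooth, and $V\cap Y$ has codimension at least two. Also $B\ne0$, since $k(X^*)\not\subset K$.

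Choose a reduced divisor $\Delta\subset B_K$ such that, over its complement, $a:Y\to B$ is étale and $Y$ coincides with $Y_0$. Choose a smooth $\bar B$ such that $\bar\Delta$ contains no orbit. For this, take a fan refining the normal fan of the Newton polytope of $\Delta$ on the generic torus fibre.

Let $\mathrm{vol}$ be the invariant volume form of $B$. Let $\sigma$ be a logarithmic $m$-canonical form on $Y_0$, and put $\varphi=\sigma/a^*\mathrm{vol}^m$. On the normalization of $\bar B$ in $K(Y)$, the function $\varphi$ has poles only above $\bar\Delta$. We claim that $v(\varphi)\ge0$ almost everywhere.

The centre on $\bar B$ of an infinite place is invariant. By Step 2 it does not lie in $\bar\Delta$. So only finite places centred on $\Delta$ remain.

Let $h$ be a local equation of $\Delta$. No component of $\Delta$ is invariant, so $\{h=\partial h=0\}$ has codimension at least two. By Lemma 4.4 we may disregard places centred on this set or on $a(V\cap Y)$. At the remaining places $v(h)>0=v(h')$, so $v(h)=\delta_v$, and the centre $x$ on $Y$ lies in $Y_0$. Therefore $h\notin\mathfrak m_{Y,x}^2$, and no ramification divisor passes through $x$. So $a^*\mathrm{vol}$ does not vanish at $x$, and $v(\varphi)\ge0$.

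Hence $\varphi\in K$, and $\bar\kappa(Y_0)=0$. The components of the geometric generic fibre are conjugate, and $k$ is countable. The statement about very general fibres follows. ∎

### 4.3. The field attached to sequences of discs

**Proposition 4.6.** *Suppose that $X$ does not have property (N), and that it carries a big tame admissible form $\Theta$. Let $p,q$ be morphisms from $\bar X$ to projective spaces, possibly constant, such that $p^*\omega_{FS}$ is negligible and $q^*\omega_{FS}$ is tame.*

*After enlarging $k$, there is a Nevanlinna field $F\supset k(X)$, with tautological point $f\in X(F)$, such that:*

*(i) $K$ contains the function field of $p(\bar X)$, but not $k(X)$;*

*(ii) if $W$ is Zariski open in the target of $q$ and $\sigma\in H^0(X\cap q^{-1}W,\mathrm{Sym}^i\Omega^1_X)$, with $i\ge0$ and both defined over $k$, then $v(\sigma(f'))\ge0$ at almost every finite place at which $q(f)$ is centred in $W$.*

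*Proof.* Choose $Z_0$ large enough for all the hypotheses and for (2.2). Let it contain the zeros of the coordinates $p_i,q_i$ that do not vanish identically. Let $\xi_1,\dots,\xi_l$ be nonzero generators of $k[\bar X\setminus Z_0]$. Choose $Z_0\subset Z_1\subset\cdots$ over $k$, exhausting the proper $k$-subvarieties of $\bar X$.

As (N) fails, for each $j$ there is a $Z_j$-sequence with $\int_{\mathbb D_1}f_n^*\omega\ge c\tau_n$ for some $c>0$, after rescaling the variable.

*Step 1: the field.* Fix $j$. We may assume that $f_n^*\omega/\tau_n$ converges to $dd^cu$, with $u$ subharmonic on $\mathbb C$. After decreasing $R_n$, we can choose potentials $u_n$ of $f_n^*\omega$ with $u_n/\tau_n\to u$ in $L^1_{\rm loc}$. Write $u_n=\log\|g_n\|$ for a holomorphic lift $g_n$ of $f_n$ to $\mathbb C^{N+1}\setminus0$.

Let $\mathcal A$ be the countable differential $k$-algebra of sequences generated by the coordinates of $(g_n)$. For $a\in\mathcal A$, Cauchy's estimates show that $\tau_n^{-1}\log|a_n|$ is locally uniformly bounded above. After a diagonal extraction, it either tends to $-\infty$ locally uniformly or is bounded in $L^1_{\rm loc}$.

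The elements of the first kind form a differential prime ideal $\mathfrak p$. Put $F_j=\operatorname{Frac}(\mathcal A/\mathfrak p)$. The bound on $\lambda_{Z_j}\circ f_n$ shows that the equation of $Z_j$ is not in $\mathfrak p$. So $k[\bar X\setminus Z_j]$ maps to $F_j$.

Now pass to a subsequence of the indices $j$ such that each differential polynomial in the $\xi_i$ over $k$ is either zero in $F_j$ for all large $j$ or nonzero for all large $j$. Those of the first kind form a differential prime ideal. Let $F$ be the fraction field of the quotient. It contains $k(X)$, because the $Z_j$ exhaust the $k$-subvarieties. Any finitely many elements of $F^\times$, and relations among them, are realized in $F_j^\times$ for large $j$.

*Step 2: reduction to approximate places.* We will prove the following claim. Given $\epsilon>0$ and a finite set $\Phi\subset F^\times$ containing the $\xi_i$, there are a finite measure $m$ and functions $x_\varphi\in L^1(m)$, $\varphi\in\Phi$, with

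$$\int\max_i x_{\xi_i}^-\,dm=1,\qquad\Big|\int x_\varphi\,dm\Big|\le\epsilon.\tag{4.2}$$

Moreover, the following have $L^1$-norm at most $\epsilon$ whenever their indices lie in $\Phi$:

1. $x_{\varphi\psi}-x_\varphi-x_\psi$ and $(\min(x_\varphi,x_\psi)-x_{\varphi+\psi})^+$;
2. $(-2x_\varphi^--x_{\varphi'})^+$;
3. $x_\varphi$, if $\varphi'=0$ or $\varphi=p_i/p_{i'}$;
4. $\min\big(\min_i x_{\varphi_i}^-,\,(x_\psi-x_{\psi'})^+\big)$, where $\varphi_i=\sigma(f')/q_i^e$ and $\sigma\in H^0(X,\mathrm{Sym}^r\Omega^1_X\otimes q^*\mathcal O(e))$.

Assume the claim. Let $\Phi$ exhaust $F^\times=\{\phi_1,\phi_2,\dots\}$ and let $\epsilon\to0$. Set $x_\varphi=0$ for $\varphi\notin\Phi$. The norm $\int|x_\varphi|\,dm$ stays bounded for $\varphi\in k^\times$ and for $\varphi=\xi_i$. By (4.2) and items 1 and 2, this property is preserved by the field operations and by differentiation. So $\int|x_{\phi_i}|\,dm\le b_i$ for some constants $b_i>0$.

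Put $\|x\|=\sum 2^{-i}|x_{\phi_i}|/b_i$. Push the measure $\|x\|\,m$ forward by $x/\|x\|$ to the compact space $\prod_i[-2^ib_i,2^ib_i]$, and take a weak limit $\nu$. For every continuous function $H$ of finitely many coordinates that is positively homogeneous of degree one,

$$\int H\,d\nu=\lim\int H(x)\,dm.$$

By item 1, almost every point is a valuation. Then (4.2) and items 2 and 3 give (A1)–(A3) and (i). At a finite place, item 4 with $v(\psi)>0$ shows that $\sigma(f')$ is integral as a section of $q^*\mathcal O(e)$. This implies (ii), because a section over $X\cap q^{-1}W$ becomes global after multiplication by a homogeneous form that does not vanish at the centre.

*Step 3: a perforated disc.* To prove the claim, fix $j$ large for $\Phi$. We will choose $R$ large, then $\eta$ small, then $n$ large, and we write $\tau=\tau_n$. Constants $C$ may depend on $R$ but not on $\eta$ or $n$. Constants $C_0$ depend on none of the three.

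Along $f_n$, each $\varphi\in\Phi$ is represented by $\varphi_n=a_n/b_n$ with $a,b\in\mathcal A\setminus\mathfrak p$. For the elements $p_i/p_{i'}$ and $\varphi_i$ in items 3 and 4, include the representatives given by their defining formulas. Let $\mathcal S$ consist of these $a$ and $b$, the differences $a-b$ for $\varphi\ne1$, and the equation of $Z_0$.

The functions $a_n$, $a\in\mathcal S$, have at most $C\tau$ zeros in $\mathbb D_{2R}$. The Riesz decomposition gives

$$\frac{a_n'}{a_n}(z)=\sum_{\zeta\in\mathbb D_{2R},\ a_n(\zeta)=0}\frac1{z-\zeta}+O(\tau)\quad\text{on }\mathbb D_{3R/2}.\tag{4.3}$$

A *$t$-cluster* of these zeros is a class of the equivalence relation generated by $|\zeta-\zeta'|\le e^{-t\tau}$. Its diameter is at most $C\tau e^{-t\tau}$. The number of $t$-clusters increases with $t$ and is at most $C\tau$. By the pigeonhole principle there is $t\in[1/\eta,t^*]$, with $t^*$ independent of $n$, such that the numbers of $3t$-clusters and of $\eta t$-clusters differ by at most $\eta\tau$.

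Choose one point in each $3t$-cluster, and remove from $\mathbb D_R$ the closed disc of radius $e^{-t\tau}$ about it. Call this disc *simple* if its $3t$-cluster is also an $\eta t$-cluster. At most $2\eta\tau$ discs are not simple. Remove also the sets $\{|a_n|\le e^{-L\tau}\}$, $a\in\mathcal S$, where $L=t^*/\eta$. Let $\Omega$ be the remaining open set. The area of $\mathbb D_1\setminus\Omega$ is at most $C\eta$.

Let $m_\Omega$ be the harmonic measure of $\Omega$, integrated over base points in $\mathbb D_1\cap\Omega$ with respect to area. Let $m_R$ be the uniform measure of mass $\pi$ on $|z|=R$. For $h\ge0$ superharmonic on a neighbourhood of $\bar{\mathbb D}_R$,

$$\int h\,dm_\Omega\le\int_{\mathbb D_1}h\,dA.\tag{4.4}$$

Take $h=\log(4R/|z-\zeta|)$ and $h=C\tau-\log|a_n|$. It follows that each small circle has mass at most $C/t\tau$, and that the level sets $|a_n|=e^{-L\tau}$ have mass at most $C/L$. Consequently:

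- the inner boundary $\partial\Omega\cap\mathbb D_R$ has mass at most $C/t\le C\eta$;
- its *bad part*, formed by the non-simple circles and the level sets, has mass at most $C\eta/t$;
- on the outer circle $m_\Omega\le m_R$, and the difference has mass at most $C\eta$.

*Step 4: the error terms.* Put $x_\varphi=-\log|\varphi_n|$. We show that, with respect to $m_\Omega$, every quantity required to be small is at most $C_0\tau$.

Since $x_\varphi$ is harmonic near $\bar\Omega$, we have $|\int x_\varphi\,dm_\Omega|\le\int_{\mathbb D_1}|x_\varphi|\,dA\le C_0\tau$.

*Item 1.* On $\bar\Omega$, the elements of $\mathcal S$ have modulus between $e^{-L\tau}$ and $e^{C\tau}$. Elements of $\mathfrak p$ are eventually smaller than $e^{-M\tau}$ for every $M$. So relations in $F_j$ hold for the representatives with relative error $o(1)$. Hence the expressions in item 1 are $O(1)$. Also $x_{\varphi'}=-\log|\varphi_n'|+o(1)$, and the choice among our representatives does not matter.

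*Item 2.* We must bound $\int\log^+\varphi_n^\#\,dm_\Omega$, where $\varphi^\#=|\varphi'|/(1+|\varphi|^2)\le|\varphi'/\varphi|$. By (4.3), $\int|\varphi_n'/\varphi_n|^{1/2}dm_R\le C\tau$. Concavity of the logarithm gives

$$\int\log^+|\varphi_n'/\varphi_n|\,dm_R=O(\log\tau).\tag{4.5}$$

On the bad part, $\log^+|\varphi_n'/\varphi_n|\le t\tau+O(\log\tau)$, which contributes at most $C\eta\tau$.

On a simple circle with centre $\zeta$, (4.3) gives

$$a_n'/a_n=\frac{n_a}{z-\zeta}+O(\tau e^{\eta t\tau})$$

for an integer $n_a$. Thus $a_n=\mathrm{const}\cdot(z-\zeta)^{n_a}(1+o(1))$ on that circle. Two of $n_a,n_b,n_{a-b}$ must coincide. Otherwise the Fourier coefficient of the largest of the three monomials could not cancel in the identity $a=b+(a-b)$.

Therefore one of $\varphi_n$, $\varphi_n-1$, $1-1/\varphi_n$ has logarithmic derivative $O(\tau e^{\eta t\tau})$ on the circle. Each of these logarithmic derivatives has modulus at least $\varphi_n^\#/2$. So $\log^+\varphi_n^\#\le\eta t\tau+O(\log\tau)$, and the simple circles also contribute at most $C\eta\tau$.

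*Item 3.* Suppose that $\varphi'=0$, so $a'b-ab'\in\mathfrak p$. By Cartan's minimum modulus theorem, there is a circle $|z|=r$, $1\le r\le2$, on which $|a_n|,|b_n|\ge e^{-C_0\tau}$. Let $c_n$ be a value of $\varphi_n$ on this circle. Then $|\log|c_n||\le C_0\tau$.

Integrating $\varphi_n'$ along the circle shows that $\tau^{-1}\log|a_n-c_nb_n|\to-\infty$ there. The same holds inside, by the maximum principle, and hence locally uniformly on $\mathbb C$. So $x_\varphi=-\log|c_n|+o(1)$ on $\bar\Omega$.

For a measure $\mu$, put $U_\mu(z)=\int_{\mathbb D_{2R}}\log(4R/|z-\zeta|)\,d\mu(\zeta)$. With $\mu=f_n^*p^*\omega_{FS}$, the function $\log(\|p\|/|p_i|)\circ f_n+U_\mu$ is nonnegative and superharmonic. Its integral over $\mathbb D_1$ is at most $C_0\tau$, since $\mu$ has mass $o(\tau)$. So (4.4) gives the bound for $p_i/p_{i'}$.

*Item 4.* On the outer circle use (4.5). On the inner boundary consider

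$$\Lambda=\log^+\big(|\sigma(f_n')|/\|q\circ f_n\|^e\big)=\min_i x_{\varphi_i}^-+O(1).$$

As $f_n$ takes values in $X$, we have $dd^c\Lambda\ge-\mu$, where $\mu=e\,f_n^*q^*\omega_{FS}$. The subharmonic function $\Lambda-U_\mu$ has $L^1$-norm $O(\tau)$ on $\mathbb D_{2R}$, so it is at most $C\tau$ on $\bar{\mathbb D}_R$. By tameness, $U_\mu\le C\tau+U_{\mu'}$ with $\mu'$ of mass $o(\tau)$. By (4.4), the inner boundary contributes at most $C\eta\tau$.

*Step 5: the normalization.* Let $\mathcal G_R$ be the Green potential in $\mathbb D_R$ of area measure on $\mathbb D_1$. Let $\mathcal G_\Omega$ be its analogue in $\Omega$, extended by zero. The Poisson–Jensen formula reads

$$\int\mathcal G_\Omega\,dd^cu=\int u\,dm_\Omega-\int_{\mathbb D_1\cap\Omega}u\,dA,$$

and similarly for $\mathbb D_R$. Taking $u=|z|^2$ gives $\int(\mathcal G_R-\mathcal G_\Omega)\,dA\le C\eta$. Since $0\le\mathcal G_\Omega\le\mathcal G_R\le C$ and $\Theta$ is tame,

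$$\int(\mathcal G_R-\mathcal G_\Omega)\,f_n^*\Theta\le C\eta\tau.$$

Put $w=\lambda_{Z_0}\circ f_n$. Off $Z_0$ we have $\Theta\le dd^c(\psi_0+C_0\lambda_{Z_0})$, and $\mathcal G_R\ge\log R$ on $\mathbb D_1$. Together with (2.2), these facts give

$$c\tau\log R\le\int\mathcal G_R\,f_n^*\omega\le C_0\Big(\int w\,dm_\Omega+\int w\,dm_R+\tau\Big)+C\eta\tau.$$

By the Riesz decomposition, $\|w\|_{L^2(m_R)}\le C\tau$. Hence $\int w\,dm_R\le\int w\,dm_\Omega+C\eta^{1/2}\tau$. Finally, $\lambda_{Z_0}\le C_0(1+\max_i\log^+|\xi_i|)$. For $R$ large and then $\eta$ small, we obtain

$$T:=\int\max_i x_{\xi_i}^-\,dm_\Omega\ge C_0^{-1}\tau\log R.$$

Take $m=m_\Omega/T$. All errors are now at most $C_0/\log R$, which is less than $\epsilon$ for large $R$. This proves the claim. ∎

## 5. Type B varieties and spectral coverings

**Lemma 5.1.** *Consider a multivalued form on $X$, with its morphism $a:\Sigma\to A$. Let $F\supset k(X)$ be a Nevanlinna field in which the $P_i(f')$ are integral at almost every finite place. Assume either that $A$ is compact, or that almost every finite place is centred in $X$. Then $F'=F\cdot k(\Sigma)$ is a Nevanlinna field.*

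*Proof.* The $P_i$ are logarithmic, so the $P_i(f')$ are also integral at infinite places. Hence they lie in $K$. Let $y\in A(F')$ be the point defined by $a$. Then the $\alpha_j(y')$ are algebraic over $K$. By assumption, $y$ is centred in $A$ above almost every finite place.

Let $\sigma\ne1$ belong to the inertia group of such a valuation $v$ of $F'$. It acts trivially on the residue field, so it fixes every element algebraic over $K$. Thus $g=y-\sigma y$ satisfies $\alpha_j(g')=0$ for all $j$, and $g$ reduces to $0$ at $v$. Also $g\ne0$, because otherwise $\sigma$ would fix all the roots $\alpha_j$. By Lemma 4.3, it suffices to show that for this $g$, the valuations above finite places at which $g$ reduces to $0$ form a null set.

Let $V\subset A$ be the $k$-Zariski closure of $g$. We may assume $0\in V$, so $d=\dim V\ge1$. By the definition of $A$, some $\alpha_j$ is nonzero on $V$. Its formal primitive $H$, with $H(0)=0$, is nonzero on every branch of $V$ at $0$. Therefore

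$$\dim_k\hat{\mathcal O}_{V,0}/(H,\mathfrak m^l)=O(l^{d-1}).$$

Fix $M$ and affine coordinates on $V$ near $0$. For large $N$ there is a polynomial $P$ of degree at most $N$, nonzero on $V$, with $P\in(H)+\mathfrak m^{MN}$.

At a valuation in question, extend the embedding of Lemma 4.2 to an embedding of $F'$ into Puiseux series. The series $H(g)$ has no constant term, and its derivative is $\alpha_j(g')=0$. So $H(g)=0$, and

$$v(P(g))\ge MN\delta_v/[F':F].$$

Since $P(g)\ne0$ and $M$ is arbitrary, (4.1) shows that these valuations form a null set. ∎

**Proposition 5.2.** *A variety $S$ of Type B has a finite étale cover with property (N).*

*Proof.* Let $\beta$ be the big representation and $a:\Sigma\to A$ the morphism attached to the multivalued form. The roots have no poles, so $A$ is compact. They span the generic cotangent space, so $a$ is generically finite onto its image.

Let $\Sigma^*$ be the normalization of $\overline{a(\Sigma)}$ in $\mathbb C(\Sigma)$. Let $\Sigma^\circ\subset\Sigma^*$ be a smooth dense open set that maps to $S$. Let $\gamma_1,\dots,\gamma_r$ be meridians of the divisorial components of $\Sigma^*\setminus\Sigma^\circ$. By residual finiteness, $\beta(\pi_1(S))$ has a finite quotient in which every nontrivial $\beta(\gamma_i)$ survives. Let $S'\to S$ be the corresponding cover. We claim that $S'$ has property (N).

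The form $\Theta=\sum\sqrt{-1}\,\alpha_j\wedge\bar\alpha_j$ descends to a closed continuous form on $S'$, strictly positive at general points. Up to a constant factor, it is the direct image of a smooth form on a smooth projective generically finite cover of $\bar S'$. So it extends to a positive current $\theta+dd^c\psi_0$. The pull-back of this current to the cover differs from the smooth form by a divisor, so $\psi_0=O(\lambda_Z)$. Thus $\Theta$ is admissible and big. Its density $\sum|\alpha_j(f')|^2$ along a disc is subharmonic, so it is tame.

Suppose that (N) fails. Proposition 4.6, with $p$ and $q$ constant, gives a Nevanlinna field $F\supset k(S')$ with $k(S)\not\subset K$. By part (ii) and Lemma 5.1, $F\cdot k(\Sigma)$ is a Nevanlinna field.

Let $\Sigma'^*$ be the normalization of $\Sigma^*$ in $k(S')k(\Sigma)$. Apply Theorem 4.5 to $\Sigma^*$ and to $\Sigma'^*$, taking for $X_0$ the smooth locus. The subgroup $B\ne0$ is the same in both cases. Let $Y$ be a component of a very general fibre of $\Sigma^*\to A/B$, and let $Y'\subset\Sigma'^*$ be a component above it. Both are normal, of Kodaira dimension zero, and finite onto a translate of $B$. By Kawamata's theorem [Kaw81], they are étale over that translate. So $Y$ is an abelian variety and $Y'\to Y$ is étale.

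By generic smoothness, the meridians of $Y^\circ=Y\cap\Sigma^\circ$ in $Y$ are conjugate to some of the $\gamma_i$. They die in the chosen finite quotient, because $Y'\to Y$ is étale. By the choice of that quotient, $\beta$ kills them. Hence $\beta|_{\pi_1(Y^\circ)}$ factors through the abelian group $\pi_1(Y)$. It is then trivial by (∗), which contradicts the bigness of $\beta$. ∎

## 6. Proofs of the Main Theorem and Theorem 1.4

It remains to prove (L). We may replace $X$ by a finite étale cover or a proper birational modification, with a compactification dominating $\bar X$. Indeed, discs centred outside a proper subvariety lift, and (L) for the lifts implies (L) on $X$.

### 6.1. Complex representations

Let $\rho$ be big and reductive. We may assume that its Zariski closure is connected. It then has an isogeny onto $T\times G_1\times\dots\times G_r$, with $T$ a torus and the $G_i$ simple and adjoint. Let $a:X\to A$ be the quasi-Albanese map. In the semisimple case take $A=0$ instead.

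**Lemma 6.1.** *After such replacements of $X$, there are dominant morphisms $p_j:X\to S_j$, with each $S_j$ having property (N), such that $(p_1,\dots,p_l,a)$ is generically finite onto its image.*

*Proof.* Suppose that some $p_j$ have been constructed, and that a component $Y$ of a very general fibre has positive dimension. The image of $\pi_1(Y)$ in $T$ is finite. By bigness, some $\gamma\in\pi_1(Y)$ has nontrivial image in some $G_i$.

Zariski density is a Zariski open condition on $\operatorname{Hom}(\pi_1(X),G_i)$. Indeed, by Jordan's theorem, for a suitable fixed $e$ a subgroup is dense exactly when its $e$-th powers act irreducibly on $\operatorname{Lie}G_i$. The condition that $\gamma$ has nontrivial image is open too.

Representations with quasi-unipotent local monodromy are Zariski dense in $\operatorname{Hom}(\pi_1(X),G_i)$ [EK23]. They form a union of subvarieties defined over $\bar{\mathbb Q}$. So there is a Zariski dense $\beta:\pi_1(X)\to G_i(\bar{\mathbb Q})$ with quasi-unipotent local monodromy and $\beta(\gamma)\ne1$. By (∗), $\beta$ is Zariski dense on the general fibre $Y$.

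By [CDY22, Corollary B], after replacing $X$, the representation $\beta$ is pulled back from a big Zariski dense representation along a dominant morphism $X\to S$ with connected general fibres. We may take $S$ smooth. The local monodromy on $S$ is quasi-unipotent, since each boundary divisor is dominated by a divisor on some model of $\bar X$.

By Propositions 2.3, 3.1 and 5.2, a finite étale cover of $S$ has property (N). Pull this cover back to $X$ and add the resulting morphism to the list. It does not contract $Y$, so the fibre dimension drops. ∎

Let $A_0$ be the maximal abelian quotient of $A$, and let $\bar A$ be the standard $(\mathbb P^1)^m$-bundle compactification over $A_0$. Choose $\bar X$ mapping to $\bar A$ and to every $\bar S_j$. Using Segre embeddings, put

$$p:\bar X\to\prod\bar S_j\subset\mathbb P,\qquad q:\bar X\to\mathbb P\times A_0,\qquad\Theta=q^*\omega_{FS}.$$

The form $p^*\omega_{FS}$ is negligible, because each $S_j$ has property (N). The pull-back of a flat form on $A_0$ has subharmonic density along discs. So $\Theta$ is tame. It is also big, because the boundary of $\bar A$ is relatively ample over $A_0$ and $(p,a)$ is generically finite.

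Suppose that $X$ does not have property (N), and take $F$ from Proposition 4.6.

**Semisimple case.** Here $k(X)$ is algebraic over the function field of $p(\bar X)$, which contradicts Proposition 4.6(i). So $X$ has property (N), and Proposition 2.2 proves the Main Theorem. ∎

**Reductive case.** Let $X^*$ be the normalization in $k(X)$ of the closure of the image of $X$ in $\mathbb P\times A$. Let $b:X\to X^*$ be the induced birational morphism. Let $X_0$ be the set of smooth points of $X^*$ at which $b^{-1}$ is regular. It is isomorphic to an open subset of $X$, so it is of log general type.

Cover $\mathbb P\times A_0$ by finitely many affine open sets $W$. Their preimages $X^*_W$ are affine. By Proposition 4.6(ii) with $i=0$, almost every finite place has a centre on $X^*$.

Let $E$ be a divisorial component of $X^*\setminus X_0$ meeting $X^*_W$. By normality, $b(X)\cap E$ is not dense in $E$. Choose a rational function on $X^*_W$ whose only polar divisor is $E$. Multiply it by a high power of a regular function that vanishes on $b(X)\cap E$ but not on $E$. The result is regular on $X\cap q^{-1}W$ and still has a pole along $E$. By Proposition 4.6(ii), almost every finite place centred on $E\cap X^*_W$ is therefore centred on a fixed proper closed subset of $E$.

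So Theorem 4.5 applies. It gives a morphism from $X_0$ whose very general fibres have positive dimension and logarithmic Kodaira dimension zero. By Iitaka's easy addition theorem, this is impossible for a variety of log general type. Hence $X$ has property (N), and Theorem 1.4(1) follows. ∎

### 6.2. Positive characteristic

Let $X$ be affine of log general type, and let $\rho$ be big over a field of positive characteristic. We first construct a multivalued form for which $a:\Sigma\to A$ is generically finite, starting from the zero form.

Suppose that a component $Y$ of a very general fibre of $a$ has positive dimension. The infinite finitely generated linear group $\rho(\pi_1(Y))$ contains an element of infinite order. Its characteristic polynomial has a coefficient $c$ that is transcendental over the prime field. Specialize $\rho$ to a global function field in which $c$ remains transcendental, complete at a pole of $c$, and semisimplify over a finite extension. The resulting representation is unbounded on $\pi_1(Y)$. By (H1), multiplying our multivalued form by the form of this representation lowers the fibre dimension. After finitely many steps $a$ is generically finite.

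Since $X$ is affine, $D$ is big. If (N) fails, Proposition 4.6 therefore applies with $\Theta=0$ and $p,q$ constant. By (ii), almost every finite place is centred in $X$. By Lemma 5.1, $F\cdot k(\Sigma)$ is a Nevanlinna field, and almost all its finite places are centred in $\Sigma$.

Define $b:\Sigma\to X^*$ and $X_0$ from $a$ as in the reductive case. Then $b(\Sigma)\setminus X_0$ has codimension at least two, so Theorem 4.5 applies. As $X_0$ is of log general type, we reach the same contradiction with easy addition. This proves Theorem 1.4(2). ∎
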